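# Kulikov models for Hilbert schemes and moduli spaces of sheaves on K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every one-parameter degeneration of projective K3 surfaces and every $k$, the family of Hilbert schemes of $k$ points has, after finite base change, a model with smooth total space, reduced simple normal crossings central fibre and trivial canonical bundle. The model carries a logarithmic symplectic form. For projective Kulikov degenerations we prove the same for moduli spaces of stable sheaves of any rank, under a coprimality condition. The proof replaces a sheaf by a linked collection of its twists by real multiples of the components of the central fibre.

## 1. Introduction

We work over $\mathbb C$. Let $C$ be a smooth affine curve with an étale function $t$ having a single zero $0$, and put $C^*=C\setminus\{0\}$.

A *semistable model* is a proper flat morphism $X\to C$ from a smooth algebraic space, smooth over $C^*$, whose fibre $X_0$ is a reduced simple normal crossings divisor. It is a *Kulikov model* if $\omega_{X/C}\cong\mathcal O_X$. Following Nagai [N1], it is *good* if $\Omega^2_{X/C}(\log X_0)$ has an everywhere nondegenerate section. A good model is Kulikov, since the Pfaffian of this section trivialises $\omega_{X/C}$.

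Kulikov and Persson–Pinkham [Kul, PP] proved that a smooth projective family of K3 surfaces over $C^*$ acquires a Kulikov model after finite base change. For hyperkähler manifolds of higher dimension, the minimal model program gives only dlt models [KLSV]. The basic test case is the Hilbert scheme of $k$ points on a degenerating K3 surface.

### Previous results

- Nagai [N1] constructed good models for $k=2$ from type II degenerations.
- For all $k$, when $X_0$ has no triple points, Gulbrandsen–Halle–Hulek(–Zhang) [GHH, GHHZ] and Nagai [N2] constructed minimal dlt models with quotient singularities.
- In type III, Tschanz [Ts] and Shafi–Tschanz [ST] constructed good models as Deligne–Mumford stacks. Their coarse spaces have quotient singularities in general.

See [HHZ, §1.3] for a recent survey. For moduli of stable sheaves, Li [Li, §5] raised the problem of constructing well-behaved degenerations. Expanded degenerations have been used for curves [Gi], certain surfaces without triple points [GL, Kuh], and Quot schemes [LW, KH].

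### New results

**Theorem A.** *Let $X\to C$ be a semistable model of relative dimension two, and let $k\ge1$. There are a cover $C'\to C$, given by $t=t'^{\,e}$, a semistable model $G'\to C'$, and a projective morphism*
$$G'\to \operatorname{Hilb}^k(X/C)\times_CC'$$
*that is an isomorphism away from the central fibre. If $X$ is Kulikov, then $G'$ is good. If the dual graph of $X_0$ is bipartite, one can take $e=1$.*

Thus the Hilbert schemes of **every** degeneration of projective K3 surfaces have Kulikov models after base change, with no quotient singularities or stack structure. A type II Kulikov model needs no further base change. If $X/C$ is projective, so is $G'/C'$.

**Theorem B.** *Let $X\to C$ be a projective Kulikov model of K3 surfaces. Let $H$ and $\xi$ be line bundles on $X$, with $H$ relatively ample. Let $r\geq0$ and $\chi$ be integers with*
$$\gcd(r,\ \xi\cdot H,\ \chi)=1,$$
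*where the intersection number is taken on a fibre. Let $M^*\to C^*$ be the moduli space of $H$-stable sheaves of rank $r$, first Chern class $\xi$ and Euler characteristic $\chi$. After a base change $t=t'^{\,e}$, it has a projective good model. In type II one can take $e=1$.*

Both theorems come from a result valid in every dimension. The objects in its statement are defined in §§2–3.

**Theorem C.** *Let $X\to C$ be a semistable model of relative dimension $d$, and let $P\neq0$ be a polynomial. Assume either that $X/C$ is projective with $H$ relatively ample, or that $P$ is constant and $H=0$. Let $E$ be a flat family of coherent sheaves on the fibres of $X$, parametrised by an algebraic space $M$ of finite type over $C$. Suppose that all twists of its members by divisors supported on $X_0$ have Hilbert polynomial $P$. Then:*

1. *The space $G$ of admissible modules extending $E$ is projective over $M$, and equals $M$ over $C^*$.*
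2. *Every admissible module has locally finite projective dimension.*
3. *Admissible modules over the same fibre of the order satisfy $\operatorname{Ext}^i(F,F')^*\cong\operatorname{Ext}^{d-i}(F',F\otimes\omega_{X/C})$.*

We do not treat degenerations of $K3^{[k]}$-type manifolds that do not come from degenerations of surfaces.

### Method

We start from an idea of Chowdhury [Ch] for the relative Picard functor. She twists a line bundle by *real* multiples of components of $X_0$ and tests stability after twisting by $mH$, $m\gg0$, where the problem behaves as it does on a curve. A complementarity identity between a union of components and its complement then makes a generic stability condition select exactly one twist.

We realise real twists as sheaves. For $m\gg0$, a generic stability parameter again selects one twist; the complementarity identity becomes the equality case of (6) below. We impose all these stability conditions at once and remember the maps between the selected twists. The result is a module over a noncommutative order, and this module is perfect.

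We also use ideas from noncommutative crepant resolutions [VdB], weight polytopes and their subdivisions [GGMS, Ka, La], configurations of lattices [Fa], and exact linked series and nets [Os, EL].

## 2. The order of real twists

In §§2–5 we work in the setting of Theorem C. Write $X_0=Y_1+\dots+Y_n$, where each $Y_i$ is smooth but possibly disconnected. We may assume $n\ge2$, since otherwise $X/C$ is smooth.

For $a\in\mathbb Z^n$, put $\mathcal O(a)=\mathcal O_X(\sum a_iY_i)$ and $E(a)=E\otimes\mathcal O(a)$. We write $e_A$ for the indicator vector of a set $A$, $\mathbf 1$ for $(1,\dots,1)$, and $\max a$ for the largest entry of $a$. Multiplication by $t$ identifies $\mathcal O(a+\mathbf 1)$ with $\mathcal O(a)$. Put $L=\mathbb Z^n/\mathbb Z\mathbf 1$.

### Simplices

The hyperplanes $\theta_i-\theta_{i'}\in\mathbb Z$ triangulate $L_{\mathbb R}$. A simplex $\sigma$ with $\ell$ vertices is represented by a chain
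$$a^1<\dots<a^\ell<a^1+\mathbf 1$$
for the product order on $\mathbb Z^n$. Put $a^{j+\ell}=a^j+\mathbf 1$ and write $a^j-a^{j-1}=e_{D_j}$. The *blocks* $D_1,\dots,D_\ell$ partition $\{1,\dots,n\}$. Write $D_J=\bigcup_{j\in J}D_j$.

For $\tau>0$, the formula
$$\theta=\tau a^\ell-\sum_{j=1}^\ell c_je_{D_j}\tag{1}$$
gives coordinates $c\in\mathbb R^\ell/\mathbb R\mathbf 1$ on the affine span of $\tau\sigma$. The simplex itself is given by $c_1\le\dots\le c_\ell\le c_1+\tau$. Put $c_{j+\ell}=c_j+\tau$. For $\theta\in\tau\sigma$ and $a\in\mathbb Z^n$,
$$\max(\tau a-\theta)=c_j,\quad\text{where $j\in\mathbb Z$ is least with } a\le a^j.\tag{2}$$
Indeed, $\tau a^j-\theta$ has value $c_{j'}$ on $D_{j'}$ for $j-\ell<j'\le j$, and $a$ agrees with $a^j$ somewhere on $D_j$.

Choose a finite set $\Sigma$ of representatives of the simplices of all dimensions modulo translation by $L$. Represent the vertices by $a^1=0$. Put
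$$\mathcal V^\sigma=\bigoplus_{j=1}^\ell E(a^j),$$
and let $Q^\sigma\to M$ be the relative Quot space of quotients of $\mathcal V^\sigma$ with Hilbert polynomial $P$. We identify its points with their kernels $\mathcal K$.

Fix $m\gg0$ and put $N=P(m)$. We require that, for all $\sigma\in\Sigma$ and all points of $Q^\sigma$, the sheaves $\mathcal V^\sigma(mH)$ and $\mathcal K(mH)$ are globally generated without higher cohomology. We also require that taking sections embeds $Q^\sigma$ as a closed subspace of the Grassmannian of rank $N$ quotients of $H^0(\mathcal V^\sigma(mH))$. For constant $P$ these requirements are automatic.

Put
$$\Delta=\{\lambda\in\mathbb R^\ell_{\ge0}:\textstyle\sum\lambda_j=N\},\qquad \lambda(J)=\sum_{j\in J}\lambda_j.$$
The hyperplanes $\lambda(J)\in\mathbb Z$, for $J$ proper and nonempty, cut $\Delta$ into open chambers. Let $\Lambda$ be the finite set of pairs $p=(\sigma,\text{chamber})$ with $\sigma\in\Sigma$. Choose a rational point $\lambda^p$ in each chamber. The vertex $0$ contributes one element $o\in\Lambda$.

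### The toric base

Take a lattice with coordinates $\tau$ and $c_{p,j}$, for $p\in\Lambda$ and $2\le j\le\ell_p$. Put $c_{p,1}=0$ and consider the cone
$$\mathsf K=\{0=c_{p,1}\le\dots\le c_{p,\ell_p}\le\tau\ \text{ for all }p\}.$$
Formula (1) defines linear maps $\theta_p$ from this lattice to $\mathbb Z^n$. Put
$$h_{qp}(a)=\max(\theta_p+\tau a-\theta_q).$$
Subdivide $\mathsf K$ by the hyperplanes on which two entries of some $\theta_p+\tau a-\theta_q$ agree. Only finitely many meet its interior. The subdivision is projective, and every $h_{qp}(a)$ is linear on each of its cones.

Write $z^h$ for the character corresponding to a linear form $h$. Let $B$ be the resulting toric variety, pulled back to $C$ by $t=z^\tau$. It is normal, and projective over the corresponding pullback $U$ of the affine toric variety of $\mathsf K$.

The torus $T=\prod_pT_p$, where $T_p=\mathbb G_m^{\ell_p}/\mathbb G_m$ has characters $c_{p,j}$, acts on $B$ over $C$. Over $C^*$ we have $B=T\times C^*$.

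### The order

On $X_B=X\times_CB$, define
$$\mathcal A_{qp}=\sum_{a\in\mathbb Z^n}z^{h_{qp}(a)}\mathcal O(a)\ \subset\ \mathcal O_{X_B}[1/t],\qquad \mathcal A=(\mathcal A_{qp})_{q,p\in\Lambda}.$$
This is interpreted on each toric chart. Over $C^*$, $\mathcal A$ is the full matrix algebra.

**Lemma 1.** *$\mathcal A$ is a coherent, $B$-flat, $T$-equivariant algebra. Moreover $\mathcal A_{pp}=\mathcal O$ and*
$$\mathcal A_{po}=\sum_{j=1}^{\ell_p}z^{c_{p,j}}\mathcal O(a^j).$$

*Proof.* Subadditivity of $\max$ shows that $\mathcal A$ is closed under multiplication. Equivariance is clear. We have $\mathcal A_{pp}=\sum t^{\max a}\mathcal O(a)=\mathcal O$, and the formula for $\mathcal A_{po}$ follows from (2).

Let $x\in X_0$ and $I=\{i:x\in Y_i\}$. Étale locally, choose equations $x_i$ of $Y_i$ with $\prod_{i\in I}x_i=t$. They define a smooth map to $\mathbb A^I$. Letting the entries of $a$ outside $I$ tend to $-\infty$, we see that $\mathcal A_{qp}$ is generated by the monomials
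$$z^{h^I_{qp}(a)}x^{-a},\qquad a\in\mathbb Z^I/\mathbb Z\mathbf 1,\tag{3}$$
where $h^I$ is the maximum over $I$.

These monomials form an $\mathcal O_B$-basis of a module over $\mathcal O_B[x_i:i\in I]/(\prod x_i-t)$. That module is finitely generated, because $h^I_{qp}(a+e_i)=h^I_{qp}(a)$ whenever $\max a-a_i$ exceeds a fixed constant. Its flat pullback is $\mathcal A_{qp}$. ∎

## 3. Admissible modules and projectivity

### Weight polytopes

Fix $\sigma\in\Sigma$ and a geometric point $\mathcal K\subset\mathcal V=\bigoplus\mathcal V_j$ of $Q^\sigma$. Let $\pi_J$ be the projection onto $\mathcal V_J=\bigoplus_{j\in J}\mathcal V_j$. For $w\in\mathbb R^\ell$, put $\pi_w=\pi_J$, where $J$ is the set on which $w$ is maximal. Say that $\mathcal K$ *splits along $J$* if $\pi_J\mathcal K\subset\mathcal K$.

Give $\mathcal V_j$ weight $w_j$. Let $\operatorname{in}_w\mathcal K\subset\mathcal V$ be the associated graded of $\mathcal K$ for the increasing weight filtration. Then
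$$\operatorname{in}_{e_J}\mathcal K=\pi_J\mathcal K\oplus(\mathcal K\cap\mathcal V_{J^c}),\qquad \pi_w\mathcal K\subset\operatorname{in}_w\mathcal K,\qquad \pi_w(\operatorname{in}_{-w}\mathcal K)\subset\mathcal K.\tag{4}$$

Let $\Pi(\mathcal K)\subset\Delta$ be the convex hull of the multidegrees of the nonzero Plücker coordinates of $\mathcal K$. For integral $w$, the point $\operatorname{in}_w\mathcal K$ is the limit in $Q^\sigma$, as $s\to0$, obtained by scaling the $j$-th component of the quotient map by $s^{w_j}$. It is therefore obtained by retaining the Plücker coordinates on the face $\Phi$ of $\Pi(\mathcal K)$ where $w$ is minimal. The same holds for real $w$, by approximation. We denote this point by $\mathcal K|_\Phi$. In particular,
$$\begin{aligned}\min_{\Pi(\mathcal K)}\lambda(J)&=h^0\big((\mathcal V_J/\pi_J\mathcal K)(mH)\big),\\ \max_{\Pi(\mathcal K)}\lambda(J)&=h^0\big((\mathcal V_J/(\mathcal K\cap\mathcal V_J))(mH)\big).\end{aligned}\tag{5}$$

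It also follows that $w$ is constant on $\Pi(\mathcal K)$ exactly when $\mathcal K$ splits along all level sets of $w$. Applying this to faces gives two facts. Every edge is parallel to some $e_i-e_j$, and every face of dimension less than $\ell-1$ lies in one of the hyperplanes $\lambda(J)\in\mathbb Z$.

For $p\in\Lambda$ with simplex $\sigma$, let $Q_p\subset Q^\sigma$ be the open locus where $\lambda^p\in\Pi(\mathcal K)$. On this locus $\Pi(\mathcal K)$ contains the entire chamber of $p$. Thus $Q_p$ is both the stable and the semistable locus for $T_p$, with the Plücker linearisation shifted by $\lambda^p$.

Stabilisers on $Q_p$ are trivial, because an element fixing $\mathcal K$ splits it along its eigenspaces. Hence $Q_p\to Q_p/T_p$ is a torsor, and $Q_p/T_p$ is projective over $M$.

### The space $G$

A left $\mathcal A$-module decomposes as $F=\bigoplus_pF_p$ under the diagonal idempotents $\varepsilon_p$. If $F_o=E$, multiplication by $z^{c_{p,j}}\mathcal O(a^j)$ gives maps $\phi_{p,j}:E(a^j)\to F_p$. Together they give $\phi_p:\mathcal V^\sigma\to F_p$.

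**Definition.** A flat family of $\mathcal A$-modules with $F_o=E$ is *admissible* if every $\phi_p$ is surjective and defines a point of $Q_p$.

This is an open condition. By Lemma 1, an admissible module is a quotient of $\mathcal A\varepsilon_o\otimes E$ and is determined by the $\phi_p$. Conversely, it is a closed condition on a collection of flat quotients $\phi_p$ that they define a quotient module of $\mathcal A\varepsilon_o\otimes E$. So admissible modules are parametrised by a closed $T$-invariant subspace
$$\widetilde G\subset B\times_C\prod\nolimits_{M}Q_p.$$
The action of $T$ is free. Put $G=\widetilde G/T$.

*Proof of Theorem C(1).* The space $G$ is quasi-projective over $M$, because $B$ has a $T$-linearised ample bundle.

Over $C^*$, Morita equivalence gives a unique module extending $E$ at each point of $B$. All its $\phi_{p,j}$ are isomorphisms, so its polytopes equal $\Delta$ and it is admissible. Thus $G=M$ over $C^*$.

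For properness, take a discrete valuation ring $\mathfrak o$ with fraction field $K$, and a $K$-point of $G$ over an $\mathfrak o$-point of $M$. Lift it to $\widetilde G(K)$. Since $Q_p/T_p$ is proper over $M$, after acting by $T(K)$ we may assume that all $\phi_p$ extend to $\mathfrak o$-points of $Q_p$.

Put $u_{p,j}=z^{c_{p,j+1}-c_{p,j}}\in K$ for $1\le j\le\ell_p$. The module structure gives
$$\phi_{p,j+1}\circ\iota=u_{p,j}\,\phi_{p,j},$$
where $\iota:E(a^j)\to E(a^{j+1})$ is the natural map and the indices of $\phi_p$ are cyclic. The left side is defined over $\mathfrak o$. The map $\phi_{p,j}$ is nonzero on the special fibre, because $\lambda^p_j>0$. Therefore $u_{p,j}\in\mathfrak o$.

The exponents of the $u_{p,j}$ generate the cone dual to $\mathsf K$. So the point of $U(K)$ extends over $\mathfrak o$, and hence so does the point of $B(K)$. The resulting $\mathfrak o$-point lies in the closed subspace $\widetilde G$. ∎

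## 4. Interpolating between the stable twists

The next lemma recovers a twist at every real parameter from finitely many stable ones.

**Lemma 2.** *Fix $\sigma\in\Sigma$ and a closed point of $M$. Over it, let finitely many points $\mathcal K_p\in Q^\sigma$ be given, together with $c^p\in\mathbb Z^\ell/\mathbb Z\mathbf 1$. Suppose that the polytopes $\Pi_p=\Pi(\mathcal K_p)$ are full-dimensional and cover $\Delta$, and that*
$$\pi_{c^q-c^p}\mathcal K_p\subset\mathcal K_q\quad\text{for all }p,q.$$
*Then $\mathbb R^\ell/\mathbb R\mathbf 1$ has a polyhedral decomposition into relatively open cells, and there are points $\mathcal K_c\in Q^\sigma$ depending only on the cell of $c$, such that:*

*(a) The vertices are the $c^p$, and $\mathcal K_{c^p}=\mathcal K_p$. Closed cells are defined by inequalities $c_i-c_j\le\gamma$ with $\gamma\in\mathbb Z$.*

*(b) $\mathcal K_c$ splits along $J$ exactly when $e_J$ is tangent to the cell of $c$. These $e_J$ span its tangent space.*

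*(c) $\mathcal K_{c+\epsilon w}=\operatorname{in}_w\mathcal K_c$ for small $\epsilon>0$.*

*(d) $\pi_{c'-c}\mathcal K_c\subset\mathcal K_{c'}$ for all $c,c'$.*

*(e) $\mathcal K_c=\bigcap_p\pi_{c^p-c}^{-1}\mathcal K_p$.*

*Proof.* If $c^p=c^q$, the hypothesis gives $\mathcal K_p=\mathcal K_q$. Discard repetitions.

*Step 1: the polytopes tile $\Delta$.* For $p\ne q$, let $J$ be the set where $c^q-c^p$ is maximal. Then $\pi_J\mathcal K_p\subset\mathcal K_q\cap\mathcal V_J$. By (5),
$$\min_{\Pi_p}\lambda(J)\ \ge\ \max_{\Pi_q}\lambda(J).\tag{6}$$
Thus the interiors are disjoint. Both sheaves in the preceding inclusion are summands of points of $Q^\sigma$, so they are globally generated after twisting by $mH$. Equality in (6) therefore forces $\pi_J\mathcal K_p=\mathcal K_q\cap\mathcal V_J$.

Suppose $\Pi_p\cap\Pi_q$ has codimension one. Apply (6) also with $p,q$ exchanged, and let $J'$ be the set where $c^q-c^p$ is minimal. Both $\lambda(J)$ and $\lambda(J')$ are constant on the intersection. As $J$ and $J'$ are disjoint, $J'=J^c$. Hence
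$$c^q-c^p=\gamma e_J\ \text{ with }\gamma>0,\qquad \operatorname{in}_{e_J}\mathcal K_p=\operatorname{in}_{-e_J}\mathcal K_q.\tag{7}$$

*Step 2: the tiling is regular.* Consider the one-form on the interior of $\Delta$ equal to $-\langle c^p,d\lambda\rangle$ on $\Pi_p$. By (7), its tangential components agree across every interface of codimension one. It is therefore closed as a current, and equals $dg$ for a continuous piecewise affine function $g$ on $\Delta$.

By (6) and (7), the slope of $g$ along a general line increases at each crossing. So $g$ is convex. Since the $c^p$ are distinct, its maximal domains of linearity are the $\Pi_p$.

*Step 3: the dual decomposition.* Let $\Phi(c)$ be the face of this subdivision on which $g+\langle c,\cdot\rangle$ is minimal. The cells are the fibres of $c\mapsto\Phi(c)$. Define
$$\mathcal K_c=\mathcal K_p|_{\Phi(c)}\quad\text{for any }\Pi_p\supset\Phi(c).$$
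Any two such polytopes are joined by a chain meeting in facets that contain $\Phi(c)$. So (7) shows that $\mathcal K_c$ is well defined.

A vertex $\lambda$ belongs to $\Phi(c)$ exactly when $g+\langle c,\cdot\rangle$ is nondecreasing along all edges leaving $\lambda$. For an edge of $\Pi_p$ in direction $e_i-e_j$, this says $c_i-c_j\ge c_i^p-c_j^p$. This gives (a).

The tangent space of a cell consists of the vectors constant on $\Phi(c)$, which gives (b). The face $\Phi(c+\epsilon w)$ is the face of $\Phi(c)$ minimising $w$, which gives (c). For $w=c'-c$, (c) and (4) show that $\pi_w\mathcal K_{c+uw}$ is nondecreasing in $u$. This gives (d).

*Step 4: proof of (e).* One inclusion is (d). Let $\zeta$ be a local section of the right side. For each $j$ we find a set $J\ni j$ along which $\mathcal K_c$ splits and for which $\pi_J\zeta\in\mathcal K_c$. This suffices, since these $\pi_J$ act on $\mathcal V/\mathcal K_c$ and the product of the $1-\pi_J$ is zero.

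If $\lambda_j=0$ on $\Phi(c)$, then $\mathcal V_j\subset\mathcal K_c$ by (5). Take $J=\{j\}$.

Otherwise choose $\lambda\in\Phi(c)$ with $\lambda_j>0$. Comparing $\lambda$ with the points $\lambda+\epsilon(e_i-e_j)\in\Delta$ shows that each $c'_i-c'_j$ is bounded below as $c'$ ranges over the closed cell of $c$. Normalise $c'_j=0$. By (a), the closed cell is stable under coordinatewise minimum. It therefore has a least element, which is a vertex $c^p$.

The set $J$ where $c^p-c$ is maximal contains $j$. By (c), $\mathcal K_c=\operatorname{in}_{c-c^p}\mathcal K_p$. This splits along $J$, with $J$-summand $\mathcal K_p\cap\mathcal V_J$, which contains $\pi_J\zeta$. ∎

## 5. Admissible modules are perfect

Parts (2) and (3) of Theorem C are clear over $C^*$. Fix an admissible module $F$ at a closed point of $\widetilde G$ over $0$, with image $b\in B$. From now on in this section, $E$ denotes the sheaf $F_o$ on $X_0$.

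After acting by $T$, we may assume that $b$ is the limit of a one-parameter subgroup given by a lattice point of $\mathsf K$ with $\tau>0$. Evaluate $\tau$, $c_{p,j}$ and $\theta_p$ at this lattice point, and keep the same notation for the resulting integers and vectors.

### A graded algebra containing $\mathcal A_b$

Pull back along the corresponding formal arc, on which $t=s^\tau$. For $\theta\in\mathbb Z^n$, put
$$\mathcal O_\theta=\sum_a s^{\max(\tau a-\theta)}\mathcal O(a).$$
In the graded algebra $\bigoplus_\theta\mathcal O_\theta$, set the unit $s^{-1}\in\mathcal O_{\mathbf 1}$ equal to $1$, and set $s\in\mathcal O_0$ equal to $0$. This gives a commutative $L$-graded algebra $S$ on $X_0$, with
$$S_{\tau a}=\mathcal O(a)|_{X_0},\qquad (\mathcal A_b)_{qp}=S_{\theta_q-\theta_p}.$$

Let $y_i\in S_{e_i}$ be the class of $1\in\mathcal O_{e_i}$, and put $y_A=\prod_{i\in A}y_i$. Then $y_1\cdots y_n=0$. For $\theta\in L$, let $\langle\theta\rangle$ be its representative with minimum entry zero. We have
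$$S_\theta=\sum_ay^{\langle\theta-\tau a\rangle}S_{\tau a}.\tag{8}$$

At a closed point $x\in X_0$, use $I$ and $x_i$ as in Lemma 1, and étale local rings. The elements $y_i$ for $i\notin I$, and $x^{-a}\in S_{\tau a}$, are homogeneous units. Setting them equal to $1$ identifies graded $S_x$-modules with modules over
$$\overline S=R/(y_I),\qquad R=\mathcal O_{X,x}[y_i:i\in I]/(y_i^\tau-x_i),\tag{9}$$
graded by the finite group $\mathbb Z^I/(\tau\mathbb Z^I+\mathbb Z\mathbf 1)$. Indeed, the bases (3) become the monomials in the $y_i$ not divisible by $y_I$. The ring $R$ is regular and local, and the $y_i$ are part of a regular system of parameters.

### Extending $F$ to all degrees

Put $\widetilde E=S\otimes_{S_0}E$. For a lattice point $\theta\in\tau\sigma$, the monomials $y^{\langle\theta-\tau a^j\rangle}$ define a map $\phi_\theta:\mathcal V^\sigma\to\widetilde E_\theta$. It is surjective by (2). If $\theta,\theta'\in\tau\sigma$ have coordinates $c,c'$, then
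$$y^{\langle\theta'-\theta\rangle}\phi_\theta=\phi_{\theta'}\pi_{c'-c}.\tag{10}$$
This follows from $y_1\cdots y_n=0$ and the identity
$$\langle\theta'-\theta\rangle+\langle\theta-\tau a^j\rangle=\langle\theta'-\tau a^j\rangle+\big(\max(c'-c)-(c'_j-c_j)\big)\mathbf 1.$$

For $\sigma\in\Sigma$, call the points $\eta=\theta_p+\tau a$, where $p$ has simplex $\sigma$, the *marked points of $\sigma+a$*. Let $\mathcal N_\eta$ be the kernel of $\widetilde E_\eta\to F_p(a)$. Since $F$ is a module,
$$S_{\eta'-\eta}\,\mathcal N_\eta\subset\mathcal N_{\eta'}\tag{11}$$
for all marked points $\eta,\eta'$. In particular, $\mathcal N_\eta$ depends only on $\eta$.

By (10), (11) and admissibility, Lemma 2 applies to every $\sigma\in\Sigma$. Here the covering hypothesis holds because $\Lambda$ contains every chamber. By translation, we obtain cells and subsheaves $\mathcal K^\sigma_\theta\subset\mathcal V^\sigma$ on the affine span of every $\tau\sigma$.

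**Lemma 3.** *There is a graded quotient $S$-module $\widetilde F$ of $\widetilde E$ such that $\widetilde F_{\theta_p}=F_p$ for all $p$, and $\widetilde F_\theta=\mathcal V^\sigma/\mathcal K_\theta^\sigma$ whenever $\theta\in\tau\sigma$. On $\widetilde F$,*
$$\ker y_A=\operatorname{im}y_{A^c}\quad\text{for every }A\subset\{1,\dots,n\}.\tag{12}$$

*Proof.* For a lattice point $\theta\in\tau\sigma$, define
$$\mathcal N^\sigma_\theta=\{\zeta\in\widetilde E_\theta:\ y^{\langle\eta-\theta\rangle}\zeta\in\mathcal N_\eta\text{ for all marked points $\eta$ of }\sigma\}.$$
By (10) and Lemma 2(e), $\phi_\theta^{-1}\mathcal N^\sigma_\theta=\mathcal K^\sigma_\theta$. So $\widetilde E_\theta/\mathcal N_\theta^\sigma$ has Hilbert polynomial $P$. Lemma 2(d) gives
$$y^{\langle\theta'-\theta\rangle}\mathcal N_\theta^\sigma\subset\mathcal N_{\theta'}^\sigma.\tag{13}$$

If $\eta\in\tau\sigma$ is a marked point of any simplex, then $\mathcal N_\eta\subset\mathcal N^\sigma_\eta$ by (11). Equality follows by comparing Hilbert polynomials.

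Now let $\sigma'$ be a face of $\sigma$ and $\theta\in\tau\sigma'$. Applying (13) to the marked points of $\sigma'$ gives $\mathcal N^\sigma_\theta\subset\mathcal N^{\sigma'}_\theta$. Again equality holds.

Thus $\mathcal N_\theta=\mathcal N^\sigma_\theta$ is independent of $\sigma$, and it is compatible with translation by $\tau L$. The open segment from $\theta$ to $\theta\pm e_A$ crosses no hyperplane $\theta_i-\theta_{i'}\in\mathbb Z$, so its endpoints lie in a common simplex $\tau\sigma$. In particular, (13) gives $y_i\mathcal N_\theta\subset\mathcal N_{\theta+e_i}$. By (8), $\mathcal N$ is a submodule. Put $\widetilde F=\widetilde E/\mathcal N$.

For (12), we may assume $A$ proper and nonempty. Choose $\tau\sigma$ containing $\theta$ and $\theta'=\theta-e_A$. Then $A=D_J$ for some $J$, and $c'=c+e_J$. By Lemma 2(a), the open segment between them lies in a single cell. So Lemma 2(c) gives
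$$\pi_J\mathcal K_c=\mathcal K_{c'}\cap\mathcal V_J,\qquad \mathcal K_c\cap\mathcal V_{J^c}=\pi_{J^c}\mathcal K_{c'}.$$
By (10), the maps $y_{A^c}:\widetilde F_\theta\to\widetilde F_{\theta'}$ and $y_A:\widetilde F_{\theta'}\to\widetilde F_\theta$ are induced by $\pi_J$ and $\pi_{J^c}$. The two equalities say that the kernel of each is the image of the other. ∎

### The degrees of the syzygies

**Lemma 4.** *Let $I\subset\{1,\dots,n\}$ be nonempty. Suppose the Koszul complex of $(y_i)_{i\in I}$ on $\widetilde F$ is not exact in degree $\theta$. Then $\theta-\eta$ is constant on $I$ for some marked point $\eta$.*

*Proof.* Put $W^A=y_A\widetilde F_{\theta-e_A}\subset\widetilde F_\theta$. By (12) there are exact sequences
$$0\to W^A\to\widetilde F_\theta\xrightarrow{y_{A^c}}\widetilde F_{\theta-e_A}\xrightarrow{y_A}W^A\to0.$$
As $A$ ranges over subsets of $I$, these form an exact sequence of cubical diagrams. The second cube is constant, so its total complex is exact. The total complex of the third is the Koszul complex in degree $\theta$. Consequently the total complex of the cube $(W^A)_{A\subset I}$ is not exact.

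For $a\in L$, let $Z_a$ be the set of zero entries of $\langle\theta-\tau a\rangle$. Let $W_a\subset\widetilde F_\theta$ be the image of $E(a)$ under the corresponding monomial. By (8),
$$W^A=\sum_{Z_a\cap A=\varnothing}W_a.\tag{14}$$
Partition $\{1,\dots,n\}$ into *residue classes* according to $\theta_i\bmod\tau$. Each $Z_a$ lies in one residue class.

Call a set $D$ *splitting at $\theta$* if it is a union of residue classes and $W^D\cap W^{D^c}=0$. For such $D$, (14) gives
$$W^A=W^{A\cup D}\oplus W^{A\cup D^c}.$$
If $I$ met both $D$ and $D^c$, each summand cube would be constant in some direction, and hence exact. Therefore **$e_D$ is constant on $I$ for every splitting set $D$ at $\theta$.**

We next translate this notion into the language of Lemma 2. Let $\tau\sigma$ be any simplex containing $\theta$, and let $D=D_J$ be a union of residue classes. With $j$ as in (2), we have $W_a\subset W_{a^j}$, $Z_a\subset Z_{a^j}$ and $D_j\subset Z_{a^j}$. So $W^{D^c}$ and $W^D$ are the images of $\mathcal V_J$ and $\mathcal V_{J^c}$. Hence
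$$D\text{ is splitting at }\theta\iff\mathcal K^\sigma_\theta\text{ splits along }J.\tag{15}$$
This equivalence holds at every lattice point and for every simplex containing it.

Now choose $\sigma$ with $\theta$ in the relative interior of $\tau\sigma$. Its blocks are the residue classes. Let $\Gamma$ be the cell of $\theta$, and choose a vertex $\eta$ of the polytope $\overline\Gamma\cap\tau\sigma$. This polytope is defined by integral bounds on differences of coordinates, so $\eta$ is a lattice point. By Lemma 2(b) and (15), $\eta-\theta$ is a linear combination of vectors $e_D$ with $D$ splitting at $\theta$. It is therefore constant on $I$.

It remains to show that $\eta$ is marked. Let $\tau\sigma'$ be the face containing $\eta$ in its relative interior. If $\eta$ is not a marked point of $\sigma'$, Lemma 2(a),(b) give a proper nonempty splitting set $D$ at $\eta$. The vector $e_D$ is tangent to $\tau\sigma'$. By (15), it is also tangent to the cell of $\eta$ in the decomposition for $\sigma$, and that cell lies in $\overline\Gamma$. Thus $\eta\pm\epsilon e_D\in\overline\Gamma\cap\tau\sigma$, contradicting the choice of $\eta$. ∎

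*Proof of Theorem C(2).* Fix $x\in X_0$, and let $\overline F$ be the finite graded $\overline S$-module corresponding to $\widetilde F_x$ under (9).

Choose $i\in I$. The regular local ring $R/(y_i)$ has a periodic free resolution over $\overline S$, with differentials $y_i$ and $y_{I\setminus\{i\}}$. By (12), it is Tor-independent of $\overline F$. Thus
$$\overline F\otimes^{\mathbf L}_{\overline S}\mathbb C=(\overline F/y_i\overline F)\otimes^{\mathbf L}_{R/(y_i)}\mathbb C$$
is bounded. So the minimal graded free resolution of $\overline F$ is finite.

Let $\gamma$ be a degree that is not the class of any $\theta_p$. By Lemma 4, the Koszul complex of the $y_i$ is exact in degree $\gamma$. The remaining regular parameters of $R$ can be chosen of degree zero. Hence $\operatorname{Tor}^R_*(\overline F,\mathbb C)_\gamma=0$.

Since $y_I$ has degree zero, the change-of-rings sequence for $\overline S=R/(y_I)$ gives
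$$\operatorname{Tor}^{\overline S}_j(\overline F,\mathbb C)_\gamma\cong\operatorname{Tor}^{\overline S}_{j-2}(\overline F,\mathbb C)_\gamma\quad\text{for all }j.$$
These groups therefore vanish.

Thus $\widetilde F_x$ has a finite resolution by finite sums of the modules $S_x(-\theta_p)$. Take the direct sum of its components in the degrees $\theta_q$, $q\in\Lambda$. The result is a finite resolution of $F_x$ by sums of the projective modules $\mathcal A_{b,x}\varepsilon_p$. ∎

*Proof of Theorem C(3).* The matrix trace maps $\mathcal A$ to $\mathcal O$. We claim that its trace pairing gives
$$\mathcal A_b\cong R\mathcal Hom_{\mathcal O_{X_0}}(\mathcal A_b,\mathcal O_{X_0}).\tag{16}$$

In (9), the degree zero ring $R_0$ is the ring of invariants of $\mu_\tau^I\cap SL_I$. It is normal and Gorenstein [Wa]. The extension $R_0\subset R$ is étale in codimension one, and $R$ is maximal Cohen–Macaulay over $R_0$. So the trace pairing identifies $R$ with $R\operatorname{Hom}_{R_0}(R,R_0)$. Up to a nonzero scalar, the trace is projection to degree zero. Reducing modulo $y_I$ and taking the degrees $\theta_q-\theta_p$ proves (16).

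For a perfect module $F$, also in families, the matrix trace and evaluation define
$$\operatorname{tr}:R\mathcal Hom_{\mathcal A}(F,F)=R\mathcal Hom_{\mathcal A}(F,\mathcal A)\otimes^{\mathbf L}_{\mathcal A}F\to R\mathcal Hom_{\mathcal O}(F,\mathcal O)\otimes^{\mathbf L}_{\mathcal A}F\to\mathcal O.$$
For perfect $\mathcal A_b$-modules, composition and trace give a map
$$R\mathcal Hom_{\mathcal A_b}(F',F)\to R\mathcal Hom_{\mathcal O}\big(R\mathcal Hom_{\mathcal A_b}(F,F'),\mathcal O\big).$$
Using local finite projective resolutions, (16) shows that it is an isomorphism. Grothendieck duality on the proper Gorenstein space $X_0$ now proves (3). The duality pairing is composition followed by trace. ∎

## 6. Construction of the semistable models

Now let $d=2$.

**Proposition 5.** *Suppose $M$ is proper over $C$. Let $M^*$ be an open and closed subspace of $M|_{C^*}$ that is smooth over $C^*$. Assume:*

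*(i) The Kodaira–Spencer map identifies each tangent space of a fibre of $\widetilde G\to B$ with $\operatorname{Ext}^1(F,F)$.*

*(ii) The dimensions of $\operatorname{Hom}(F,F)$ and $\operatorname{Hom}(F,F\otimes\omega_{X/C})$ are constant on $\widetilde G$.*

*Then, after a base change $t=t'^{\,e}$, $M^*$ has a semistable model projective over $M\times_CC'$. This model is good if $X$ is Kulikov. If $n=2$, one can take $e=1$.*

*Proof.* *Smoothness over $B$.* The universal module and $\mathcal A$ are flat over the base. By Theorem C(2), a sufficiently high local syzygy is flat over the base with projective fibre, and hence is locally projective. So the universal module is perfect.

It follows that $R\mathcal Hom_{\mathcal A}(F,F)$ is locally a bounded complex of coherent sheaves flat over $\widetilde G$. Its derived pushforward $\mathcal E$ is perfect and commutes with base change. Hence $\chi(F,F)$ is locally constant.

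By Theorem C(3), only $\operatorname{Ext}^0$, $\operatorname{Ext}^1$ and $\operatorname{Ext}^2$ can be nonzero. By (ii) and duality, the outer two have constant dimension. So $u=\dim\operatorname{Ext}^1(F,F)$ is locally constant.

Let $\widetilde G^\circ$ be the closure of $M^*\times T$ in $\widetilde G$. At a closed point $g\in\widetilde G^\circ$ over $b$, hypothesis (i) gives a surjection
$$\widehat{\mathcal O}_{B,b}[[v_1,\dots,v_u]]\twoheadrightarrow\widehat{\mathcal O}_{\widetilde G,g}.$$
The source is a domain of dimension $\dim B+u$, since $B$ is normal. Near $g$, the smooth $B$-space $M^*\times T$ has relative dimension $u$, again by (i). So the target has dimension at least $\dim B+u$, and the surjection is an isomorphism. Thus $\widetilde G^\circ$ is open and closed in $\widetilde G$, and smooth over $B$.

*The symplectic form.* Suppose $\omega_{X/C}$ is trivial. The space $\widetilde G^\circ$ is reduced and the Ext dimensions are locally constant. So the cohomology sheaves of $\mathcal E$ on it are locally free and commute with base change. By (i), $\mathcal H^1(\mathcal E)=T_{\widetilde G^\circ/B}$.

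Composition, trace and integration against the relative volume form define a bilinear form on this bundle. It is nondegenerate by Theorem C(3). Over $C^*$, Morita equivalence identifies it with Mukai's two-form on $M^*$ [Mu; HL, Ch. 10]. By density it is alternating and $T$-invariant everywhere.

*Resolving the toric base.* We use the following theorem [KKMS, Ch. III]. For some $e\geq 1$, a projective rational subdivision of a rational polytope has a projective refinement into simplices that are unimodular for the lattice scaled by $1/e$.

Apply it to our subdivision of $\mathsf K\cap\{\tau=1\}$. We obtain a projective $T$-equivariant morphism $B'\to B\times_CC'$ that is an isomorphism away from $t'=0$. Here $B'$ is smooth, and its central fibre is the reduced toric boundary. Put
$$\widetilde G'=\widetilde G^\circ\times_BB',\qquad G'=\widetilde G'/T.$$
The map $\widetilde G'\to B'$ is smooth and $\widetilde G'\to G'$ is a torsor. So $G'$ is smooth, with reduced simple normal crossings central fibre. It is projective over $M\times_CC'$ by Theorem C(1).

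The action of $\operatorname{Lie}T$ trivialises $T_{B'/C'}(-\log B'_0)$. Therefore
$$T_{\widetilde G'/C'}(-\log\widetilde G'_0)=T_{\widetilde G'/B'}\oplus(\operatorname{Lie}T\otimes\mathcal O).$$
It follows that $T_{\widetilde G'/B'}$ is the pullback of $T_{G'/C'}(-\log G'_0)$. When $X$ is Kulikov, the invariant form descends, and $G'$ is good.

If $n=2$, then $\Sigma$ consists of a vertex and an edge. The maximal cones of the subdivision are
$$0\le c_{p_1,2}\le\dots\le c_{p_N,2}\le\tau.$$
Their toric charts are affine spaces, with $t$ the product of the coordinates. So we may take $B'=B$ and $e=1$. ∎

### Proof of Theorem A

Take $M=\operatorname{Hilb}^k(X/C)$, $P=k$, and $E=\mathcal O_\Xi$, where $\Xi$ is the universal subspace. Twisting preserves length, so Theorem C applies. The space $M$ is proper over $C$. It is smooth over $C^*$ by Fogarty's theorem [Fo].

An admissible module is a quotient of $\mathcal A\varepsilon_o$. Conversely, the $o$-component of such a quotient determines $\Xi$. So $\widetilde G$ is open in the Quot functor of the $\mathcal A$-module $\mathcal A\varepsilon_o$.

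At $F=\mathcal A_b\varepsilon_o/\mathcal I$, the tangent space of the fibre is $\operatorname{Hom}(\mathcal I,F)$. There is an exact sequence
$$0\to\operatorname{Hom}(F,F)\to H^0(\mathcal O_\Xi)\to\operatorname{Hom}(\mathcal I,F)\to\operatorname{Ext}^1(F,F)\to H^1(\mathcal O_\Xi)=0.$$
The sheaf $\mathcal O$ is central in $\mathcal A$, and the ideal of $\Xi$ annihilates $F$. Thus $H^0(\mathcal O_\Xi)$ acts on $F$, and the first map is an isomorphism. This proves (i) and shows $\dim\operatorname{Hom}(F,F)=k$. Since $\omega_{X/C}|_\Xi$ is trivial, (ii) follows.

Apply Proposition 5. If the dual graph is bipartite, group the components into two smooth divisors, so that $n=2$. ∎

### Proof of Theorem B

Here $P(m)=\tfrac12rH^2m^2+(\xi\cdot H)m+\chi$. Since $H^2$ is even, the hypothesis says that no prime divides both $r$ and all values of $P$.

We first construct a projective parameter space whose central fibre contains only simple sheaves. In this step the $Y_i$ are the irreducible components of $X_0$. Take
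$$\mathcal W=\mathcal O^{w_0}\oplus\bigoplus_i\mathcal O(Y_i)^{w_i},\qquad w_i>0,\qquad w=\operatorname{rk}\mathcal W,$$
and define semistability using the Hilbert polynomial of $E\otimes\mathcal W$. This is twisted semistability [Yo], or equivalently Simpson semistability for $\mathcal End(\mathcal W)$-modules. Over $C^*$ it is ordinary semistability. It has a quasi-projective relative moduli space [Si, Thm. 4.7], which is proper by Langton's argument [HL, §2.B].

The condition that all twists by components have Hilbert polynomial $P$ is open and closed. Let $M$ be the corresponding part of the moduli space.

**Claim.** *For suitable $\mathcal W$, every sheaf parametrised by $M$ is stable.*

A strictly semistable sheaf $E$ has a subsheaf $E'$ with
$$\chi(E'\otimes\mathcal W(mH))=\nu wP(m),\qquad 0<\nu<1.\tag{17}$$
If $r=0$, take $\mathcal W=\mathcal O$ instead. The values of $P$ are coprime, so (17) is impossible.

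Let $r>0$. If a sheaf on $X_0$ has ranks $r_i$ on the components, put $Z=\sum r_iY_i$. Twisting by $Y_i$ changes the linear coefficient of its Hilbert polynomial by $Y_i\cdot Z\cdot H$. Moreover,
$$Z^2\cdot H=-\sum_{i<j}(r_i-r_j)^2\,Y_i\cdot Y_j\cdot H.$$
Since $X_0$ is connected, all these changes vanish only when the $r_i$ are equal. In particular, $E$ has rank $r$ on every component.

For a subsheaf $E'$, there are finitely many possibilities for $Z$, and $Z$ determines $\nu$. Comparing linear coefficients in (17) gives
$$\sum_i\frac{w_i}{w}\,(Y_i\cdot Z\cdot H)\ \in\ \nu\,(\xi\cdot H)+\tfrac12\mathbb Z.$$
For nonconstant ranks, this places $(w_i/w)$ in a locally finite union of hyperplanes. Choose $(w_i/w)$ outside that union, with $w$ coprime to $r$.

Then, on every fibre, (17) forces $\nu=r'/r$ for an integer $0<r'<r$. The denominator of $\nu$ divides $r$ and every $wP(m)$. This contradicts coprimality and proves the claim.

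A universal sheaf now exists étale locally on $M$, uniquely up to line bundles from the base. Such twists do not change $Q^\sigma$, $\widetilde G$ or the complexes $R\mathcal Hom(F,F)$, so these constructions descend. The Plücker bundles descend after tensoring with $\det H^0(E(mH))^{-1}$. Thus $G\to M$ is projective, and the proof of Proposition 5 applies unchanged.

Admissibility and stability of $F_o$ are open conditions. So the tangent space of a fibre of $\widetilde G\to B$ is the space of first-order deformations of $F$, namely $\operatorname{Ext}^1(F,F)$. This is (i).

Since $F_o$ generates $F$, restriction embeds $\operatorname{End}(F)$ in $\operatorname{End}(F_o)=\mathbb C$. As $\omega_{X/C}$ is trivial, (ii) holds.

Finally, $M^*$ is open and closed in $M|_{C^*}$. It is smooth over $C^*$ by Mukai's theorem [Mu; HL, §6.2]. Proposition 5 gives a projective good model. In type II the dual graph is a chain, so we can group the components into two smooth divisors when constructing $G$, and take $e=1$. ∎

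## References

- [Ch] A. Chowdhury, *Compactifying the relative Picard functor over degenerations of varieties*, arXiv preprint (2016).
- [EL] E. Esteves, F. de León, *Polymatroidal tilings and the Chow class of linked projective spaces*, arXiv:2508.14799.
- [Fa] G. Faltings, *Toroidal resolutions for some matrix singularities*, Progr. Math. 195 (2001).
- [Fo] J. Fogarty, *Algebraic families on an algebraic surface*, Amer. J. Math. 90 (1968).
- [GGMS] I. Gelfand, M. Goresky, R. MacPherson, V. Serganova, *Combinatorial geometries, convex polyhedra, and Schubert cells*, Adv. Math. 63 (1987).
- [GHH] M. Gulbrandsen, L. Halle, K. Hulek, *A GIT construction of degenerations of Hilbert schemes of points*, Doc. Math. 24 (2019).
- [GHHZ] M. Gulbrandsen, L. Halle, K. Hulek, Z. Zhang, *The geometry of degenerations of Hilbert schemes of points*, J. Algebraic Geom. 30 (2021).
- [Gi] D. Gieseker, *A degeneration of the moduli space of stable bundles*, J. Differential Geom. 19 (1984).
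- [GL] D. Gieseker, J. Li, *Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces*, J. Differential Geom. 40 (1994).
- [HHZ] L. Halle, K. Hulek, Z. Zhang, *Degenerations of generalized Kummer varieties*, arXiv:2604.14890.
- [HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge (2010).
- [Ka] M. Kapranov, *Chow quotients of Grassmannians I*, Adv. Soviet Math. 16 (1993).
- [KH] P. Kennedy-Hunt, *The logarithmic Quot space: foundations and tropicalisation*, arXiv:2308.14470.
- [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339 (1973).
- [KLSV] J. Kollár, R. Laza, G. Saccà, C. Voisin, *Remarks on degenerations of hyper-Kähler manifolds*, Ann. Inst. Fourier 68 (2018).
- [Kuh] N. Kuhn, *Degeneration of sheaves on fibered surfaces*, arXiv:2305.19984.
- [Kul] V. Kulikov, *Degenerations of K3 surfaces and Enriques surfaces*, Math. USSR Izv. 11 (1977).
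- [La] L. Lafforgue, *Chirurgie des grassmanniennes*, CRM Monograph Series 19 (2003).
- [Li] J. Li, *A degeneration of stable morphisms and relative stable morphisms*, arXiv:math/0009097.
- [LW] J. Li, B. Wu, *Good degeneration of Quot-schemes and coherent systems*, Comm. Anal. Geom. 23 (2015).
- [Mu] S. Mukai, *Symplectic structure of the moduli space of sheaves on an abelian or K3 surface*, Invent. Math. 77 (1984).
- [N1] Y. Nagai, *On monodromies of a degeneration of irreducible symplectic Kähler manifolds*, Math. Z. 258 (2008).
- [N2] Y. Nagai, *Symmetric products of a semistable degeneration of surfaces*, arXiv:1609.02306.
- [Os] B. Osserman, *A limit linear series moduli scheme*, Ann. Inst. Fourier 56 (2006).
- [PP] U. Persson, H. Pinkham, *Degeneration of surfaces with trivial canonical bundle*, Ann. of Math. 113 (1981).
- [Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS 79 (1994).
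- [ST] Q. Shafi, C. Tschanz, *From logarithmic Hilbert schemes to degenerations of hyperkähler varieties*, arXiv:2512.21190.
- [Ts] C. Tschanz, *Good models of Hilbert schemes of points over semistable degenerations*, arXiv:2402.10209.
- [VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
- [Wa] K. Watanabe, *Certain invariant subrings are Gorenstein I*, Osaka J. Math. 11 (1974).
- [Yo] K. Yoshioka, *Twisted stability and Fourier–Mukai transform I*, Compositio Math. 138 (2003).
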